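\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\eJ}{e_{\mathrm J}}
\newcommand{\psum}{\sideset{}{'}\sum}

\title{The order-disorder transition for the three-dimensional
Ohta-Kawasaki energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the loss of global minimality of the uniform state for the diffuse
interface Ohta-Kawasaki energy on a three-dimensional torus, with estimates
that are uniform in the size of the torus. For small interface width $\eps$,
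the transition in a macroscopic sample is shown to occur at the background
density
$-1+\frac{3}{2\sqrt[3]{5}}\eps^{2/3}-\frac{5}{24}\eps+O(\eps^{4/3})$.
Past this point minimizers consist of nearly spherical droplets. Their energy
is that of a Yukawa gas in a critical window, and has a second order term
given by the jellium energy beyond it. We also determine the order of the
transition in the macroscopic limit for fixed small $\eps$. It is continuous:
at distance $t$ from the threshold the energy gain is asymptotic to a multiple
of $t/|\ln t|^3$, and the droplets form a sphere packing of asymptotically
maximal density.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The Ohta-Kawasaki energy, proposed in \cite{OK} for diblock copolymer melts,
is a standard model of patterns created by the competition between surface
tension and Coulomb repulsion. On the three-dimensional flat torus $\TT_\ell$
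of side $\ell$ it reads
\begin{equation}\label{OK}
\E_\eps(u):=\int_{\TT_\ell}\Big(\frac{\eps^2}{2}|\nabla u|^2
+\frac14(1-u^2)^2+\frac12(u-\bar u)(-\Delta)^{-1}(u-\bar u)\Big)dx,
\end{equation}
and it is minimized over $u\in H^1(\TT_\ell)$ with mean $\bar u$. We consider
$\bar u\in[-1,0]$, the case of positive $\bar u$ being symmetric, and write
\[
\bar u=-1+\lambda\eps^{2/3},\qquad
e_\eps(\lambda,\ell):=\ell^{-3}\big(\min\E_\eps-\E_\eps(\bar u)\big)\le0 .
\]
The order-disorder transition is the point at which the constant $u=\bar u$
ceases to be a minimizer. One would like to know where it takes place, what
its order is, and which pattern appears, above all when $\eps$ is small but
fixed and $\ell\to\infty$.

Bounds and criteria for the minimality of the constant were given in
\cite{CPW,Mur,IZ}, and the two-dimensional problem was analyzed in
\cite{Mur,GMS1,GMS2}. In three dimensions, the regime of finitely many
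droplets was treated in \cite{CP}. Our starting point is the theorem of
Kn\"upfer, Muratov and Novaga \cite[Theorem 1.1]{KMN}. They fix $\ell$ and
$\lambda$, let $\eps\to0$, and find a constant $\lambda_c$ such that the volume
fraction of $\{u>0\}$ is
$\frac12(\lambda-\lambda_c)_+\eps^{2/3}+o(\eps^{2/3})$ and
$\eps^{-4/3}e_\eps\to-(\lambda-\lambda_c)_+^2$. They express $\lambda_c$
through Gamow's liquid drop model. That model has since been solved by Chodosh
and Gianocca \cite{CG}, and the two results together give
\[
\lambda_c=\frac{3}{2\sqrt[3]{5}} .
\]
These results do not say whether minimizers of \eqref{OK} are exactly constant
below $\lambda_c$, which is shown in \cite{KMN} for a sharp interface model
only. They also do not reach the next order in the energy or the limit
$\ell\to\infty$. For the unscreened sharp interface model, which has no such
transition, the leading term at low density was found in \cite{KMN16,EFK} and
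the second term by Frank, Lewin and Seiringer \cite{FLS}.

Here we address these questions for the energy \eqref{OK} itself. Let
$\Gamma(x):=1/(4\pi|x|)$, let $G$ be the Green's function of
$-\Delta+\kappa^2$ on $\TT_\ell$ with $\kappa:=1/\sqrt2$, and set
\[
R_*:=\frac{\sqrt[3]{5}}{\sqrt2},\qquad
q:=2|B_{R_*}|=\frac{10\sqrt2\,\pi}{3},\qquad
g_\ell:=\lim_{x\to0}(G-\Gamma)(x)
=-\frac{\kappa}{4\pi}+\sum_{n\in\Z^3\setminus\{0\}}
\frac{e^{-\kappa\ell|n|}}{4\pi\ell|n|}.
\]
Our first result locates the transition.

\begin{theorem}\label{t:threshold}
Given $\ell_0>0$, there are $\eps_0,C>0$ such that for all $\eps\le\eps_0$ and
$\ell\ge\ell_0$ there is a number $\lambda_c(\eps,\ell)$ with the following
properties.
\begin{enumerate}[(i)]
\item The constant $\bar u$ is the only minimizer if
$\lambda<\lambda_c(\eps,\ell)$, and is not a minimizer if
$\lambda>\lambda_c(\eps,\ell)$. If $\lambda=\lambda_c(\eps,\ell)$, both
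$\bar u$ and a non-constant function are minimizers.
\item $\big|\lambda_c(\eps,\ell)-\lambda_c-\frac14qg_\ell\,\eps^{1/3}\big|
\le C\eps^{2/3}$.
\item The limit
$\lambda_c(\eps,\infty):=\lim_{\ell\to\infty}\lambda_c(\eps,\ell)$ exists, and
\[
\lambda_c(\eps,\infty)=\frac{3}{2\sqrt[3]{5}}-\frac5{24}\,\eps^{1/3}
+O(\eps^{2/3}).
\]
\end{enumerate}
\end{theorem}

Since $g_\ell$ decreases from $+\infty$ to $-\kappa/(4\pi)$, minimizers at
$\lambda=\lambda_c$ are, for small $\eps$, constant on small tori and
non-constant on large ones. The second result describes the non-constant
minimizers. In it, $\eJ<0$ is the jellium energy for the kernel $\Gamma$,
recalled in Sec.~\ref{s:jel}.

\begin{theorem}\label{t:energy}
Fix $\ell_0,\Lambda>0$. The following hold as $\eps\to0$, uniformly for
$\ell\ge\ell_0$ and $0\le\lambda\le\Lambda$.
\begin{enumerate}[(i)]
\item For every non-constant minimizer $u$ there are $N\ge1$ points
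$x_1,\dots,x_N$, the droplet centers, at mutual distances $\gg\eps^{1/3}$,
such that $u<\bar u$ outside the balls of radius $(R_*+o(1))\eps^{1/3}$ around
them, and
$\|u(x_i+\eps^{1/3}\,\cdot\,)+1-2\cdot\one_{B_{R_*}}\|_{L^1(B_3)}=o(1)$
for every $i$.
\item If $\lambda=\lambda_c+\tau\eps^{1/3}$ with $\tau$ bounded, then
\[
\eps^{-2}e_\eps(\lambda,\ell)=\frac1{\ell^3}
\min_{n\ge0,\ y_1,\dots,y_n\in\TT_\ell}
\Big\{\Big(\frac{q^2g_\ell}{2}-2q\tau\Big)n
+\frac{q^2}{2}\sum_{i\ne j}G(y_i-y_j)\Big\}+o(1).
\]
\item If $(\lambda-\lambda_c)\eps^{-1/3}\to+\infty$, then
$N=(1+o(1))\,q^{-1}(\lambda-\lambda_c)\ell^3\eps^{-1/3}$ and
\[
\eps^{-4/3}e_\eps(\lambda,\ell)=-(\lambda-\lambda_c)^2
+(\eJ+o(1))\,q^{2/3}(\lambda-\lambda_c)^{4/3}\eps^{2/9}.
\]
\end{enumerate}
\end{theorem}

Our main result concerns a fixed value of $\eps$. Let $\kappa_\eps$ be the
smallest positive root of
$\eps^2\kappa_\eps^4-(3\bar u^2-1)\kappa_\eps^2+1=0$, with $\bar u$ taken at
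$\lambda=\lambda_c(\eps,\infty)$.

\begin{theorem}\label{t:kepler}
For every sufficiently small $\eps>0$ there is $A_\eps>0$, with $A_\eps\to2q$
as $\eps\to0$, for which the following holds. Keep $\eps$ fixed, set
$\lambda=\lambda_c(\eps,\infty)+t$, and let $t\to0^+$ and
$\ell/|\ln t|\to\infty$. Then
\[
e_\eps(\lambda,\ell)=-(1+o(1))\,\sqrt2\,A_\eps\kappa_\eps^3\eps^{5/3}\,
\frac{t}{|\ln t|^3}.
\]
Every minimizer has $N=(1+o(1))\sqrt2\,(\kappa_\eps\ell/|\ln t|)^3$ droplets,
and all but $o(N)$ of their centers are at distance at least
$(1-o(1))|\ln t|/\kappa_\eps$ from every other center.
\end{theorem}

Thus the transition, which is of first order on every finite torus, is
continuous in the macroscopic limit. The factor $\sqrt2$ is Kepler's constant:
the balls of diameter $(1-o(1))|\ln t|/\kappa_\eps$ around the well separated
centers form a packing whose density tends to $\pi/\sqrt{18}$. In particular,
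the centers cannot form a body-centered cubic lattice near the threshold,
although this lattice is the best one for the Coulomb energy \cite{MN} that
governs Theorem~\ref{t:energy}(iii). Close packing next to the disordered phase
was predicted by Semenov \cite{Sem} for a different model of copolymers; see
\cite{LW} for related transitions among Yukawa lattices. We do not prove that
minimizers are periodic, and we do not select one of the close packings.

The proofs work with the Euler-Lagrange equation in place of
$\Gamma$-convergence. We bound the potential uniformly in $\ell$ and classify
the local limits of minimizers by means of \cite{CG}. The energy is then
compared with that of point charges interacting through the screened kernel,
whose role in this problem goes back to \cite{Mur}. For fixed $\eps$ such a
comparison is too coarse, since the energies at stake tend to zero with $t$.
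We therefore split a minimizer exactly into functions on $\R^3$, one for each
droplet, and show that the error in the energy is dominated by the repulsion
between the droplets. No uniqueness or non-degeneracy of the diffuse droplet is
needed. The quartic form of the potential is used throughout.

Section~\ref{s:setting} fixes the notation and states the results that we
quote. Section~\ref{s:structure} establishes the droplet structure.
Theorems~\ref{t:threshold} and \ref{t:energy} are proved in
Sec.~\ref{s:points}, and Theorem~\ref{t:kepler} in Sec.~\ref{s:fixed}.

\section{Setting}\label{s:setting}

We write $Y_k(x):=e^{-k|x|}\Gamma(x)$,
$D(\psi):=\iint_{\R^3\times\R^3}\Gamma(x-y)\psi(x)\psi(y)\,dx\,dy$ and
$D(E):=D(\one_E)$. Functions on a torus are identified with periodic functions
on $\R^3$.

\subsection{The diffuse interface energy}

Put $\delta:=\eps^{2/3}$, $L:=\ell\delta^{-1/2}$, $m:=-\bar u=1-\lambda\delta$,
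$a:=3m^2-1$ and $s:=\lambda-\lambda_c$. With
$\phi(x):=u(\eps^{1/3}x)-\bar u$ we have
$\E_\eps(u)-\E_\eps(\bar u)=\eps^{5/3}J(\phi)$, where
\[
J(\phi):=I(\phi)+\frac12\|\phi\|_{\dot H^{-1}}^2,\qquad
I(\phi):=\int\Big(\frac\delta2|\nabla\phi|^2+\frac1\delta F(\phi)\Big)dx,
\]
and $\phi$ ranges over the functions in $H^1(\TT_L)$ of mean zero. We use two
expressions for $F$:
\[
F(\phi)=\frac a2\phi^2-p(\phi)=W_m(\phi)-\delta\mu\phi^2,\qquad
p(\phi):=m\phi^3-\frac{\phi^4}{4},\quad
W_m(\phi):=\frac{\phi^2(\phi-2m)^2}{4},
\]
where $\mu:=(1-m^2)/(2\delta)$ equals $\lambda+O(\delta)$ for bounded
$\lambda$. We also set
$\ee(\phi):=\frac\delta2|\nabla\phi|^2+\frac1\delta W_m(\phi)$.

The same formulas define $J_\infty$ on
$\mathcal A_\infty:=H^1(\R^3)\cap\dot H^{-1}(\R^3)$, a space in which
$\Delta C_c^\infty(\R^3)$ is dense. If $\phi=-\Delta v$, the non-local term is
$\frac12\int|\nabla v|^2$, so the energy is a local functional of $v$. Both on
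$\TT_L$ and on $\R^3$,
\begin{equation}\label{QS}
J(m\psi)=m^2\Big(Q(\psi)+\frac{m^2}{\delta}S(\psi)\Big),
\end{equation}
where the functionals
\[
Q(\psi):=\int\Big(\frac\delta2|\nabla\psi|^2-\frac{\psi^2}{2\delta}\Big)
+\frac12\|\psi\|^2_{\dot H^{-1}},\qquad
S(\psi):=\int\Big(\frac{\psi^2}2+\frac{\psi^2(\psi-2)^2}4\Big)
\]
do not depend on $m$. For $0<L\le\infty$ define $m_L\in[0,1]$ by
$m_L^2:=\max\{0,\sup_{\psi\ne0}(-\delta Q(\psi)/S(\psi))\}$, and let
$\lambda_c(\eps,\ell):=(1-m_L)/\delta$. A related criterion appears in
\cite{IZ}.

\begin{lemma}\label{l:mono}
Let $m\in[0,1]$. Then $\inf J<0$ if and only if $m<m_L$, and $J(\phi)>0$ for
all $\phi\neq0$ if $m>m_L$. Moreover, $m_L\le m_\infty$ and $m_L\to m_\infty$
as $L\to\infty$.
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{QS}, and for $m=0$ from
$J(\phi)=Q(\phi)+\frac1{4\delta}\int\phi^4$. If $J(-\Delta v)<0$ for a smooth
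periodic $v$, cutting $v$ off at the boundary of a large cube gives
$\inf J_\infty<0$. If $\inf J_\infty<0$, then $J_\infty(-\Delta v)<0$ for some
$v\in C^\infty_c(\R^3)$, whose support fits in every large torus.
\end{proof}

\subsection{The whole space energy}

Let $\sigma:=2\sqrt2/3$. For $E\subset\R^3$ of finite volume and perimeter
$P(E)$, let
\[
\mathcal G(E):=\sigma P(E)+2D(E)-4\lambda_c|E|.
\]
Chodosh and Gianocca \cite[Theorem 1.1 and Corollary 1.2]{CG} proved that balls
are the only minimizers of $P(E)+\frac12\iint_{E\times E}|x-y|^{-1}$ at each
volume up to $5(2-2^{2/3})/(2^{2/3}-1)\approx3.51$, that no minimizer exists at
larger volumes, and that the least energy per volume is attained by balls of
volume $5/2$. Dilate by $(\pi\sigma)^{1/3}$, and note that
$\mathcal G(B_R)=|B_R|(3\sigma/R+\frac45R^2-4\lambda_c)$ has a non-degenerate
minimum, equal to zero, at $R=R_*$. This gives the following statement.

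\begin{theorem}[\cite{CG}]\label{t:CG}
We have $\mathcal G(E)\ge0$, with equality only for null sets and balls of
radius $R_*$. There is $c>0$ such that $\mathcal G(E)\ge c(2|E|-q)^2$ whenever
$\big|2|E|-q\big|\le c$.
\end{theorem}

Note that $R_*<1.3$. Fix a smooth radial cutoff $0\le\zeta\le1$, equal to $1$
on $B_{3/2}$ and supported in $B_2$, and define the trial droplet
$f(x):=2m\zeta(x)/(1+e^{\sqrt2m(|x|-R_*)/\delta})$. Apart from the cutoff, this
is the optimal transition profile for $W_m$. For bounded $\lambda$, direct
integration gives $\int|\nabla f|\le C$ and
\begin{equation}\label{trial}
\|f-2\cdot\one_{B_{R_*}}\|_{L^1}+\|F'(f)\|_{L^1}\le C\delta,\qquad
I(f)+\tfrac12D(f)=-2qs+O(\delta).
\end{equation}

\subsection{Jellium and sphere packings}\label{s:jel}

For a ball $B$ and points $y=(y_1,\dots,y_N)$ let
\[
\mathcal J(B;y):=\sum_{i<j}\Gamma(y_i-y_j)-\sum_i(\Gamma*\one_B)(y_i)
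+\tfrac12D(B).
\]
Let $\mathcal J_n$ be its infimum over $n$ points of $\R^3$ when $|B|=n$, and
let $G_0$ be the mean zero Green's function of $-\Delta$ on $\TT_L$.

\begin{theorem}[\cite{LN}, {\cite[Theorem 1]{LLS}}]\label{t:jel}
The limit $\eJ:=\lim_{n\to\infty}\mathcal J_n/n$ exists, and as $N\to\infty$,
\[
\min_{x_1,\dots,x_N\in\TT_L}\Big\{\sum_{i<j}G_0(x_i-x_j)
+\frac N2\lim_{x\to0}(G_0-\Gamma)(x)\Big\}=(\eJ+o(1))\frac{N^{4/3}}L .
\]
\end{theorem}

It is known that $-1.451\le4\pi\eJ\le-1.444$; see \cite{FLS}. For a periodic
set of points we always let the first $N$ points represent its classes modulo
the period lattice. The symbol $\sum'$ denotes $\sum_{i=1}^N\sum_{j\ne i}$,
where $j$ runs over the whole periodic set.

The next lemma is a version of the Graf-Schenker localization \cite{GS}, which
serves the same purpose in \cite{FLS}. We use balls of varying radii, in the
spirit of \cite{HS}.

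\begin{lemma}\label{l:slide}
There is a radially non-increasing $h:\R^3\to[0,1]$, supported in
$\overline B_1$, such that $\Gamma(1-h)$ is bounded and positive definite, and
such that $h_T:=h(\cdot/T)$ has the following property. For every periodic set
$\{y_j\}$ with $N$ points in a cell of volume $\mathcal V$,
\begin{equation}\label{slide}
\frac12\psum(\Gamma h_T)(y_i-y_j)
+\Big(\frac{\mathcal V}2-N\Big)\int\Gamma h_T\ \ge\ (\eJ-o(1))\mathcal V
\end{equation}
as $T\to\infty$, uniformly with respect to the set.
\end{lemma}

\begin{proof}
Let $\chi:=\one_{B_{1/2}}/|B_{1/2}|$. The probability density $\chi*\chi$ is
bounded and radially non-increasing. Hence
$\chi*\chi=\int_0^1|B_r|^{-1}\one_{B_r}\,d\nu(r)$ for a probability measure
$\nu$ with $\int r^{-3}d\nu<\infty$. Set
\[
h(x):=\int_0^1\frac{|B_{r/2}\cap B_{r/2}(x)|}{|B_{r/2}|}\,d\nu(r).
\]
The integrand equals $1-\frac{3|x|}{2r}+\frac{|x|^3}{2r^3}$ for $|x|\le r$, so
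Newton's theorem gives $\Gamma(1-h)=\Gamma*\chi*\chi$. This function is bounded
and positive definite.

Let $\beta(R)$ be the infimum of $\mathcal J(B_R;y)/|B_R|$ over all finite
families $y$ in $B_R$. Averaging over the center of the ball shows that the
left side of \eqref{slide} is at least $\mathcal V\int\beta(Tr/2)\,d\nu(r)$.
For $n$ points we have $\mathcal J(B_R;y)\ge c\,n(n-1)/R-CnR^2$, so
$\beta(R)\ge-C/R$ for bounded $R$. By Fatou's lemma it suffices to show that
$\liminf_{R\to\infty}\beta(R)\ge\eJ$.

Given $n$ points in $B=B_R$, let $B'=B_{R'}$ have volume
$n':=\max\{n,\lceil|B|\rceil\}$, and let $V:=n'-|B|$. The potential of the
shell $B'\setminus B$ equals a constant $\alpha\in[V/(4\pi R'),V/(4\pi R)]$ in
$B$ and is at most $\alpha$ elsewhere. Placing $n'-n$ further points at
infinity, we get
\[
\mathcal J_{n'}\le\mathcal J(B';y)
\le\mathcal J(B;y)-\alpha(n-|B|)+\tfrac12\alpha V .
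\]
If $n<n'$, then $V<1$ and the last two terms are $O(R^2)$. If $n=n'$, then
\[
\mathcal J(B;y)\ge(\eJ-o(1))|B|-CV+cV^2(|B|+V)^{-1/3}\ge(\eJ-o(1))|B|.
\qedhere
\]
\end{proof}

Finally, we need the Kepler conjecture, in the following form.

\begin{theorem}[Hales \cite{Hales}]\label{t:hales}
A periodic subset of $\R^3$ whose points are at mutual distances at least $d$
has at most $\sqrt2\,d^{-3}$ points per unit volume. The face-centered cubic
lattice attains this bound.
\end{theorem}

\section{Droplet structure of minimizers}\label{s:structure}

From now on $\ell\ge\ell_0$, $0\le\lambda\le\Lambda$, and $\delta$ is small
depending on $\ell_0$ and $\Lambda$. The positive constants $c,C$ depend only
on $\ell_0$ and $\Lambda$. In this section $\phi\not\equiv0$ is a minimizer of
$J$, and $z:=\phi_+$. The function $\phi$ is smooth and solves
\begin{equation}\label{EL}
-\delta^2\Delta\phi+F'(\phi)+\delta v=0,\qquad-\Delta v=\phi,
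\end{equation}
where the Lagrange multiplier is included in $v$. With
$\rho:=p'(\phi)=\phi^2(3m-\phi)$, this becomes
$(\delta^2\Delta^2-a\Delta+\delta)v=\rho$. Let $0<k<K$ be the positive roots of
$\delta^2x^4-ax^2+\delta$, so that $k\asymp\delta^{1/2}$ and
$K\asymp\delta^{-1}$, and let $Z:=(a^2-4\delta^3)^{-1/2}$. Factoring the
operator gives
\begin{equation}\label{rep}
v=\mathcal K*\rho,\qquad\mathcal K:=Z(Y_k-Y_K),\qquad
\phi=Z(K^2Y_K-k^2Y_k)*\rho .
\end{equation}
We have $\int\mathcal K=1/\delta$ and $\mathcal K\ge c\,\omega$, where
\[
\omega(x):=\frac{e^{-k|x|}}{1+|x|}.
\]

\begin{lemma}\label{l:point}
We have $-1<\phi<3$, $\rho\ge0$, $0<\delta v\le4$ and
$|\nabla\phi|\le C/\delta$.
\end{lemma}

\begin{proof}
By \eqref{rep}, $\min\rho\le\delta v\le\max\rho$. Since $\min\phi<0<\max\phi$,
evaluating \eqref{EL} at the extrema of $\phi$ gives $p'(\min\phi)<\max\rho$
and $p'(\max\phi)>\min\rho$. The function $p'$ increases on $[0,2m]$ and
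decreases elsewhere, with $p'(-m)=p'(2m)=4m^3$ and $p'(0)=p'(3m)=0$. So the
first inequality forces $\min\phi>-m$, and the second forces $\max\phi<3m$.
Hence $0\le\rho\le4$ and $0<\delta v\le4$. The gradient bound follows from
$|\phi|+\delta^2|\Delta\phi|\le C$.
\end{proof}

The mean constraint can be removed at a small cost.

\begin{lemma}\label{l:almost}
If $\psi\in H^1(\R^3)$ is supported in a ball of radius at most $L/4$ and
$|\psi|\le3$, then
\begin{equation}\label{AM}
I(\phi)\le I(\phi+\psi)+\int v\psi+\tfrac12D(\psi)
+C\delta^{1/2}\|\psi\|_{L^1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Compare $\phi$ with $\phi+\psi+b$, where $b:=-L^{-3}\int\psi$. Since
$|G_0-\Gamma|\le C/L$ on $B_{L/2}$, the non-local term increases by at most
$\int_{\TT_L}v(\psi+b)+\frac12D(\psi)+CL^{-1}\|\psi\|_{L^1}^2$. By \eqref{EL},
$\int F'(\phi)=-\delta\int v$, so
\[
I(\phi+\psi+b)-I(\phi+\psi)
\le\frac b\delta\int F'(\phi+\psi)+\frac{Cb^2L^3}\delta
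\le-b\int_{\TT_L}v+\frac{C\|\psi\|_{L^1}^2}{\delta L^3}.
\]
It remains to use $L\ge\ell_0\delta^{-1/2}$.
\end{proof}

Part (ii) of the next lemma is a one-sided version of the density estimate of
Caffarelli and C\'ordoba \cite{CC}.

\begin{lemma}\label{l:local}
Let $x_0\in\R^3$.
\begin{enumerate}[(i)]
\item $\int_{B_1(x_0)}(\ee(z)+vz)\le C$.
\item If $\phi(x_0)\ge\frac14$, then $\int_{B_r(x_0)}z^2\ge cr^3$ for
$C\delta\le r\le2$.
\item If $\phi\le\frac14$ and $v\ge v_0\ge0$ in $B_r(x_0)$, then
$\phi(x_0)\le Ce^{-r/(2\delta)}-\delta v_0/6$. In particular,
$\max\phi>\frac14$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0=0$. If $g\ge0$ is locally Lipschitz and $g\ge3$ outside $B_2$, then
\eqref{AM} with $\psi=-(z-g)_+$ gives
\begin{equation}\label{sub}
\int_{\{z>g\}}\ee(z)+\int v(z-g)_+\le\int_{\{z>g\}}\big(\ee(g)+Cz^2\big).
\end{equation}
The choice $g=3\min\{1,(|x|-1)_+/\delta\}$ proves (i).

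For (ii), take $g=g_r:=3e^{(|x|-r)/\delta}$ and let
$\Omega_r:=\{z>g_r\}\subset B_r$. The function $\Phi(r):=\int(z^2-g_r^2)_+$ is
Lipschitz, with $\Phi'=\frac2\delta\int_{\Omega_r}g_r^2$ for almost every $r$.
Put $\Psi:=\Phi+\Phi'$. As $\ee(g_r)\le Cg_r^2/\delta$ on $\Omega_r$,
\eqref{sub} yields $\int_{\Omega_r}\ee(z)\le C\Psi$. Where $z<1$ we have
$z^2\le5W_m(z)$, and so $z|\nabla z|\le C\ee(z)$. Therefore the gradient of
\[
\big(\min\{z,1\}^2-\min\{g_r,1\}^2\big)_+
\]
has $L^1$ norm at most $C\Psi$. This function is at least $\frac34$ on
$\{z\ge1,\ g_r\le\frac12\}$, so by the Sobolev inequality that set has measure
at most $C\Psi^{3/2}$. On the rest of $\Omega_r$, either
$z^2\le5\delta\ee(z)$ or $z^2\le36g_r^2$. Hence
\[
\Phi\le C(\Psi^{3/2}+\delta\Psi).
\]
By the gradient bound, $\Phi(r)\ge c\delta^3$ for $r\ge r_0:=C\delta$. For such
$r$ we obtain $\Phi'+\Phi\ge c\Phi^{2/3}$, and thus
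$\Phi'\ge\frac c2\Phi^{2/3}$ as long as $\Phi$ stays below a fixed constant.
Integration gives $\Phi(r)\ge c(r-r_0)^3$, which proves (ii).

For (iii), write $F'(\phi)=b\phi$, where $b=a-3m\phi+\phi^2\in[1,6]$ for
$-1<\phi\le\frac14$. Let $\eta(x):=\sinh(|x|/\delta)/(|x|/\delta)$, so that
$\delta^2\Delta\eta=\eta$. The function $\bar\phi:=\eta/\eta(r)-\delta v_0/6$
exceeds $\frac14$ on $\partial B_r$ and satisfies
$(-\delta^2\Delta+b)\bar\phi\ge-\delta v$. Hence $\phi(0)\le\bar\phi(0)$. If
$\phi\le\frac14$ everywhere, letting $r\to\infty$ gives $\phi\le0$, which is
impossible.
\end{proof}

We now bound the potential. As in \cite{KMN16}, the idea is to remove the
minority phase near a maximum point.

\begin{lemma}\label{l:v}
We have $v\le C$ and $\phi\ge-C\delta$.
\end{lemma}

\begin{proof}
Let $M:=\max v=v(0)$, so that $\phi(0)=-\Delta v(0)\ge0$. The function
$M-v\ge0$ vanishes at $0$ and has bounded Laplacian. By Harnack's inequality,
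$v\ge M-C$ in $B_1$. If $M$ exceeds a large constant, then parts (i) and (ii)
of Lemma~\ref{l:local} give $\phi<\frac14$ in $B_{1/2}$, and part (iii) gives
$\phi(0)<0$. So $M\le C$. At a minimum point of $\phi$, \eqref{EL} yields
$\phi\ge F'(\phi)\ge-\delta v$.
\end{proof}

\begin{theorem}[Droplet structure]\label{t:drops}
There is a function $\gamma=\gamma(\delta)\to0$ such that every minimizer
$\phi\not\equiv0$ admits a non-empty $L\Z^3$-periodic set $X=\{x_j\}$ with
$|x_i-x_j|\ge1/\gamma$ for $i\ne j$, and
\[
\phi<0\ \text{ outside }\bigcup_jB_{R_*+\gamma}(x_j),\qquad
\|\phi-2\cdot\one_{B_{R_*}(x_j)}\|_{L^1(B_3(x_j))}\le\gamma .
\]
Moreover, $v\ge c\,\omega(\cdot-x_j)$ for every $j$.
\end{theorem}

\begin{proof}
\emph{Step 1: local limits.} Let $\phi_n$ be minimizers with $\delta_n\to0$,
$\lambda_n\to\lambda$ and $\phi_n(0)\ge\frac14$. We use Lemmas~\ref{l:local}(i)
and \ref{l:v} and the Modica-Mortola compactness theorem \cite{Mod}. Along a
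subsequence, $\phi_n\to2\cdot\one_E$ in $L^1_{\rm loc}$, $v_n\to v$ locally
uniformly, and $\{\phi_n\ge\frac14\}$ converges to a closed set $\Sigma\ni0$ in
the sense of Kuratowski. We have $|E\setminus\Sigma|=0$, and by
Lemma~\ref{l:local}(ii),
\begin{equation}\label{dens}
|E\cap B_r(x)|\ge cr^3\qquad\text{for }x\in\Sigma,\ r\le2 .
\end{equation}
Since $0\le v\le C$ and $-\Delta v=2\cdot\one_E$, the Riesz decomposition gives
$v=v_\infty+2\Gamma*\one_E>0$ with a constant $v_\infty\ge0$. In particular,
$\int_E(1+|x|)^{-1}dx<\infty$. By \eqref{dens} and the divergence of the
harmonic series, there are arbitrarily large $r$ such that $\Sigma$ does not
meet $\{||x|-r|\le6\}$. Fix such an $r$. For large $n$,
Lemmas~\ref{l:local}(iii) and \ref{l:v} give $-C\delta_n\le\phi_n<0$ on
$\{||x|-r|\le5\}$. Then \eqref{EL} gives $|\nabla\phi_n|\le C$ on
$\{||x|-r|\le4\}$.

\emph{Step 2: inserting a droplet.} Let $|y|=r$ and $\psi:=f(\cdot-y)$. On the
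support of $\psi$ we have
$F(\phi_n+\psi)-F(\phi_n)-F(\psi)=F'(\psi)\phi_n+O(\phi_n^2)$. Thus
\eqref{trial} and the above bounds give
$I(\phi_n+\psi)=I(\phi_n)+I(f)+O(\delta_n)$. As $v$ is harmonic in $B_2(y)$,
the limit of \eqref{AM} is $0\le-2qs+qv(y)$. The mean of $v$ over
$\partial B_r$ tends to $v_\infty$ as $r\to\infty$. Hence $v_\infty\ge2s$.

\emph{Step 3: removing droplets.} Now take $\psi:=-(\phi_n)_+\one_{B_r}$, which
belongs to $H^1$, and let $E_r:=E\cap B_r$. By \eqref{AM} and the
Modica-Mortola lower bound,
\[
\sigma P(E_r)-4\lambda|E_r|+2\int_{E_r}v-2D(E_r)\le0 .
\]
This can be rewritten as
\[
\mathcal G(E_r)+2(v_\infty-2s)|E_r|
+4\int_{E_r}\Gamma*\one_{E\setminus E_r}\le0 .
\]
All three terms are non-negative, and $|E_r|>0$. By Theorem~\ref{t:CG}, $E=E_r$
is a ball of radius $R_*$ up to a null set. By \eqref{dens}, $\Sigma$ is the
corresponding closed ball.

\emph{Step 4: conclusion.} Fix a small $\gamma>0$. By Steps 1--3, for small
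$\delta$ each point of $\{\phi\ge\frac14\}$ lies in a ball
$B_{R_*+\gamma/2}(x')$ that contains
$\{\phi\ge\frac14\}\cap B_{2/\gamma}(x')$, and such that the stated $L^1$ bound
holds around $x'$. So $\{\phi\ge\frac14\}$ splits into distant clusters.
Choosing one center for each cluster, periodically, we obtain $X$.

Since $\rho\ge0$ and $\int_{B_2(x_j)}\rho\ge c$, \eqref{rep} gives
$v\ge c\,\omega(\cdot-x_j)$. Suppose that
$d:=\operatorname{dist}(x,X)\ge R_*+\gamma$. Lemma~\ref{l:local}(iii) with
radius $d-R_*-\gamma/2\ge c\gamma d$ gives
\[
\phi(x)\le Ce^{-c\gamma d/\delta}-c\,\delta\,e^{-2kd}/d<0
\]
for small $\delta$. Finally, let $\gamma$ tend to zero slowly with $\delta$.
\end{proof}

\section{Point charge energy $H$}\label{s:points}

In this section $k_0:=\kappa\delta^{1/2}$, $Y:=Y_{k_0}$ and
$\langle\psi,\psi'\rangle:=\int_{\R^3}\psi\,(Y*\psi')$. For an
$L\Z^3$-periodic set $X$ with $N\ge0$ points per cell, define
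\[
H(X):=-\Big(2qs+\frac{k_0q^2}{8\pi}\Big)N+\frac{q^2}2\psum Y(x_i-x_j).
\]
The periodization of $Y$ is $Y^{\rm per}(x)=\delta^{1/2}G(\delta^{1/2}x)$. So
for $s=\tau\delta^{1/2}$, the quantity $\delta^{-1/2}H$ is the expression in
braces in Theorem~\ref{t:energy}(ii). With $\bar s:=s_++k_0$ we have the
counting bound
\begin{equation}\label{count}
\psum Y(x_i-x_j)\le CN\bar s\quad\Longrightarrow\quad N\le C\delta L^3\bar s .
\end{equation}
To see this, divide $\TT_L$ into $n=\lceil k_0L\rceil^3\le C(k_0L)^3$ equal
cubes. Two points in the same cube contribute at least $ck_0$, so by the
Cauchy-Schwarz inequality the sum is at least $ck_0(N^2/n-N)$.

\begin{proposition}[Lower bound]\label{p:lower}
Let $\phi$ and $X$ be as in Theorem~\ref{t:drops}, let
$z_j:=z\one_{B_2(x_j)}$, and let $q_j:=\int z_j=q+O(\gamma)$. Then
\begin{equation}\label{lower}
J(\phi)\ge\sum_{i=1}^N\Big(-2sq_i-\frac{k_0q_i^2}{8\pi}+c(q_i-q)^2-C\delta\Big)
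+\frac12\psum\langle z_i,z_j\rangle .
\end{equation}
\end{proposition}

\begin{proof}
Write $\phi=z-\phi_-$. We have $F(-\phi_-)\ge\frac a2\phi_-^2$,
$a\ge2-C\delta$ and $\int\phi_-^2\le C\delta\int\phi_-=C\delta\int z\le
C\delta N$. Therefore
\[
J(\phi)+C\delta N\ge I(z)+\frac{\|\phi_-\|_{L^2}^2}{2k_0^2}
+\frac12\|z-\phi_-\|_{\dot H^{-1}}^2\ge I(z)+\frac12\int_{\TT_L}z\,(Y*z),
\]
where the last step is a minimization over each Fourier coefficient of
$\phi_-$. Since $z=\sum_jz_j$ and $Y\ge\Gamma-k_0/(4\pi)$, it remains to prove
that
\begin{equation}\label{self}
I(z_i)+\tfrac12D(z_i)+2sq_i\ge c(q_i-q)^2-C\delta .
\end{equation}

By Lemma~\ref{l:local}(i), $\int\ee(z_i)\le C$. Write \eqref{EL} as
$-\delta^2\Delta\phi+W_m'(\phi)=\delta(2\mu\phi-v)$, and test it with
$\eta_n(z_i)$, where
\[
\eta_n(\theta):=(\theta-m)\min\{n\theta,1\}
\max\{-1,\min\{n(\theta-2m),1\}\},\qquad\theta\ge0 .
\]
For large $n$ we have $\eta_n'\ge-1$. Letting $n\to\infty$, we get
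\[
\int(z_i-m)^2z_i|z_i-2m|\le\delta^2\int|\nabla z_i|^2+C\delta\le C\delta .
\]
As $m^2\le(z_i-m)^2+z_i|z_i-2m|$ and $\int W_m(z_i)\le C\delta$, it follows
that $\int z_i|z_i-2m|\le C\delta$. So for $0<\theta<2m$ the sets
$E_\theta:=\{z_i>\theta\}\subset B_2(x_i)$ satisfy
\begin{equation}\label{levels}
\|z_i-2\cdot\one_{E_\theta}\|_{L^1}\le\frac{C\delta}{\theta(2m-\theta)} .
\end{equation}
Let $d\pi:=\frac3{4m^3}\theta(2m-\theta)\,d\theta$, a probability measure on
$(0,2m)$. By the coarea formula,
\[
\int\ee(z_i)\ge\int\sqrt{2W_m(z_i)}\,|\nabla z_i|
\ge\sigma m^3\int P(E_\theta)\,d\pi .
\]
The quantities $\int z_i^2$, $q_i$ and $D(z_i)$ differ from $4|E_\theta|$,
$2|E_\theta|$ and $4D(E_\theta)$ by at most a constant times the left side of
\eqref{levels}, whose $\pi$-average is $O(\delta)$. Hence the left side of
\eqref{self} is at least $\int\mathcal G(E_\theta)\,d\pi-C\delta$. For
$\frac12\le\theta\le\frac32$ we have $2|E_\theta|=q_i+O(\delta)$, and
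Theorem~\ref{t:CG} gives \eqref{self}.
\end{proof}

\begin{proposition}[Upper bound]\label{p:upper}
Suppose that $|x_i-x_j|\ge5$ for $i\ne j$, and that
$\sum_{j\ne i}Y(x_i-x_j)\le C$ for all $i$. Then
$\min J\le H(X)+C\delta N$. In particular,
\begin{equation}\label{upper}
\min J\le\min H+C\delta^2L^3\bar s .
\end{equation}
\end{proposition}

\begin{proof}
Let $f_X:=\sum_jf(\cdot-x_j)$, $w:=Y*f_X$ and $\phi:=f_X-k_0^2w=-\Delta w$. The
function $w$ is subharmonic outside the balls $B_2(x_j)$ and bounded by $C$
inside them, so $0\le w\le C$. Also $\int_{\TT_L}w\le CN/\delta$ and
$\int_{\TT_L}|\nabla w|^2\le CN$. Since $F''\le2$ on $[0,2m]$,
\[
\frac1\delta F(\phi)\le\frac1\delta F(f_X)+C|F'(f_X)|+\frac{k_0^2}2w^2
+C\delta^2w .
\]
Using $\int\nabla f_X\cdot\nabla w=\int f_X\phi=O(N)$, we find that the
gradient terms of $\phi$ and $f_X$ differ by $O(\delta^2N)$. By \eqref{trial},
\[
J(\phi)\le NI(f)+\frac12\int_{\TT_L}(|\nabla w|^2+k_0^2w^2)+C\delta N
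=NI(f)+\frac12\int_{\TT_L}f_Xw+C\delta N .
\]
We have $\langle f,f\rangle=D(f)-k_0q^2/(4\pi)+O(\delta)$. Since $f$ is radial,
the mean value property of $Y$ gives
$\langle f(\cdot-x_i),f(\cdot-x_j)\rangle=(q+O(\delta))^2Y(x_i-x_j)$. Together
with \eqref{trial}, this proves the first claim.

The energy $H$ has a minimizer $X$, because $Y^{\rm per}$ is bounded below by a
positive constant. Deleting the class of $x_i$ shows that
$\sum_{j\ne i}Y(x_i-x_j)\le C\bar s$. Thus $N\le C\delta L^3\bar s$ by
\eqref{count}. To separate the points we use an argument of Lieb (see
\cite[Lemma 25]{Lewin}). The point $x_i$ minimizes
$U_i:=\sum_{j\le N,\,j\ne i}Y^{\rm per}(\cdot-x_j)$. The mean of
$Y(\cdot-x_j)$ over $\partial B_{10}(x_i)$ is at most
$(1+C\delta)\min\{Y(x_i-x_j),Y(10)\}$. If another point were within distance
$5$ of $x_i$, we would get
\[
U_i(x_i)\le(1+C\delta)\big(U_i(x_i)-Y(5)+Y(10)\big).
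\]
This is false for small $\delta$, as $U_i(x_i)\le C$. So the first claim
applies to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:threshold}]
Take $\Lambda=1>\lambda_c$, and note that $|g_\ell|\le C$.
Proposition~\ref{p:upper} with $N=1$ gives
$\min J\le-2qs+\frac12q^2g_\ell\delta^{1/2}+C\delta$. This is negative if
$s>\frac14qg_\ell\delta^{1/2}+C\delta$.

Conversely, let $\phi\not\equiv0$ be a minimizer. In the last sum of
\eqref{lower}, keep only the interaction of each droplet with its own periodic
images. For these pairs
$\langle z_i,z_j\rangle\ge(1-C\delta^{1/2})q_i^2Y(x_i-x_j)$, and
$\sum_{n\neq0}Y(Ln)\le C\delta^{1/2}$. Hence
\begin{align*}
0\ge J(\phi)
&\ge\sum_{i=1}^N\Big(-2sq_i+\frac12g_\ell\delta^{1/2}q_i^2+c(q_i-q)^2
-C\delta\Big)\\
&\ge\sum_{i=1}^Nq_i\Big(-2s+\frac12qg_\ell\delta^{1/2}-C\delta\Big),
\end{align*}
so that $s\ge\frac14qg_\ell\delta^{1/2}-C\delta$. With Lemma~\ref{l:mono}, this
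proves (ii), and also (iii) because $q\kappa/(16\pi)=5/24$.

Lemma~\ref{l:mono} also gives (i), except for the non-constant minimizer at the
threshold. To obtain it, let $\lambda\downarrow\lambda_c(\eps,\ell)$. The
minimizers are uniformly Lipschitz and have $\max\phi>\frac14$. So a
subsequence converges uniformly to a non-zero function with $J\le0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
Part (i) is Theorem~\ref{t:drops}. For a minimizer $\phi\not\equiv0$ we have
$\langle z_i,z_j\rangle\ge(1-o(1))q^2Y(x_i-x_j)$. As $J(\phi)\le0$,
\eqref{lower} and \eqref{count} give
\begin{equation}\label{N}
\psum Y(x_i-x_j)\le CN\bar s,\qquad N\le C\delta L^3\bar s .
\end{equation}
In case (ii) it follows that $N\le C\ell^3$ and
$J(\phi)\ge H(X)-o(\delta^{1/2})\ell^3$. If $0$ is a minimizer, then
$\min J=0\ge\min H$. Together with \eqref{upper}, this proves (ii).

For (iii), let $\bar\rho:=s\delta=2sk_0^2$ and $d:=(q/\bar\rho)^{1/3}$. Then
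$k_0d\to0$ and $L/d\to\infty$. We have to show that
\begin{equation}\label{goal}
\min J=-s^2\delta L^3+(\eJ+o(1))\,q^2L^3d^{-4}.
\end{equation}
The function $G_0+(k_0^2L^3)^{-1}-Y^{\rm per}$ has non-negative, summable
Fourier coefficients, so it is continuous and positive definite. Let $X$ be the
optimal configuration of Theorem~\ref{t:jel} with $N=\lceil L^3/d^3\rceil$.
Then
\[
H(X)\le-2qsN+\frac{q^2N^2}{2k_0^2L^3}+(\eJ+o(1))\frac{q^2N^{4/3}}L .
\]
The first two terms equal $-s^2\delta L^3+O(k_0)$. By \eqref{upper}, we obtain
the upper bound in \eqref{goal}. In particular, minimizers are non-constant.

For the lower bound, given a radial kernel $\mathcal Y$, set
\[
\mathcal B(\mathcal Y):=\frac12\psum\int z_i\,(\mathcal Y*z_j)
+\Big(\frac12\bar\rho^2L^3-\bar\rho\sum_{i=1}^Nq_i\Big)\int\mathcal Y .
\]
By \eqref{N}, $N\le CL^3/d^3$. Since $\int Y=k_0^{-2}$, \eqref{lower} gives
\[
J(\phi)+s^2\delta L^3\ge\mathcal B(Y)-o(L^3d^{-4}).
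\]
Fix a large $T$ and split $Y=Yh_{Td}+\mathcal Y$, with $h$ from
Lemma~\ref{l:slide}. The kernel
$\mathcal Y=e^{-k_0|x|}\,\Gamma(1-h_{Td})$ is a product of positive definite
functions. It is bounded by $C/(Td)$, and $\int\mathcal Y\ge\frac12k_0^{-2}$
for small $\delta$. Keeping only the zero Fourier mode, we find
\begin{align}
\mathcal B(\mathcal Y)
&=\frac12\int_{\TT_L}(z-\bar\rho)\,\mathcal Y*(z-\bar\rho)
-\frac12\sum_{i=1}^N\int z_i\,(\mathcal Y*z_i)\notag\\
&\ge\frac1{4k_0^2L^3}\Big(\sum_{i=1}^Nq_i-\bar\rho L^3\Big)^2
-\frac{CL^3}{Td^4}.\label{far}
\end{align}
Next, distances between points of $B_2(x_i)$ and $B_2(x_j)$ are at most
$(1+4\gamma)|x_i-x_j|$. With $T':=T/(1+4\gamma)$, the monotonicity of $h$ and
$k_0Td\to0$ give
\[
\int z_i\,\big((Yh_{Td})*z_j\big)\ge(1-o(1))\,q^2(\Gamma h_{T'd})(x_i-x_j).
\]
The other terms of $\mathcal B(Yh_{Td})$ are $O(T^2L^3d^{-4})$, so relative
errors $o(1)$ in them are negligible. Applying \eqref{slide} to the set $X/d$,
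we obtain
\[
\mathcal B(Yh_{Td})\ge\big(\eJ-o_{T\to\infty}(1)-o(1)\big)\,q^2L^3d^{-4}.
\]
Letting first $\delta\to0$ and then $T\to\infty$ proves \eqref{goal}. Finally,
the square in \eqref{far} now gives
$|\sum_{i\le N}q_i-\bar\rho L^3|\le Ck_0L^3d^{-2}=o(L^3d^{-3})$. Hence
$N=(1+o(1))L^3/d^3$.
\end{proof}

\section{The transition at fixed $\eps$}\label{s:fixed}

We now take $\ell_0=\Lambda=1$. Let $\phi$ and $X$ be as in
Theorem~\ref{t:drops}, and let $V_j\subset\R^3$ be the Voronoi cells of $X$.
Define
\[
\rho_j:=\rho\one_{V_j},\qquad v_j:=\mathcal K*\rho_j,\qquad
\phi_j:=-\Delta v_j\in\mathcal A_\infty .
\]
Then $\phi=\sum_j\phi_j$ by \eqref{rep}. We also write
$\omega_j:=\omega(\cdot-x_j)$ and $U:=\sum_j\omega_j$, and we define
$\widetilde U:=U-\omega_i$ on $V_i$.

\begin{lemma}\label{l:tails}
For every $j$ we have $|\phi_j|\le C$ and
\begin{gather}
0\le\rho_j\le C\one_{B_2(x_j)}+C\delta^2e^{-\frac32k|x-x_j|},\label{rhoj}\\
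-C\delta\omega_j\le\phi_j\le-c\delta\omega_j\quad\text{outside }B_3(x_j).
\label{phij}
\end{gather}
Moreover, for every $\beta>0$,
\begin{equation}\label{sums}
\sum_j\frac{e^{-\beta k|x-x_j|}}{1+|x-x_j|}\le C_\beta .
\end{equation}
\end{lemma}

\begin{proof}
We have $cU\le\sum_jv_j=v\le C$. So a ball of radius $1/k$ contains at most
$C/k$ points of $X$, and \eqref{sums} follows.

Let $w:=ZY_k*\rho=v+ZY_K*\rho\le C$. Outside the balls $B_2(x_j)$ we have
$-k^2w\le\phi<0$, and hence $\rho\le C\delta^2w^2$. Therefore
\[
(-\Delta+k^2-C\delta^2)w\le C\sum_j\one_{B_2(x_j)} .
\]
Since $k^2-C\delta^2\ge(0.9k)^2$, the maximum principle and \eqref{sums} give
\[
w(x)\le C\sum_j\frac{e^{-0.9k|x-x_j|}}{1+|x-x_j|}
\le Ce^{-\frac34k\operatorname{dist}(x,X)} .
\]
This proves \eqref{rhoj}.

Now $\phi_j=ZK^2Y_K*\rho_j-Zk^2Y_k*\rho_j$. By scaling,
\[
\delta^2\,Y_k*e^{-\frac32k|\cdot|}
\le\frac{C\delta^2k^{-2}e^{-k|x|}}{1+k|x|}\le C\delta^{1/2}\omega .
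\]
With $\int_{B_2(x_j)}\rho\ge c$, this gives
$c\,\omega_j\le Y_k*\rho_j\le C\omega_j$. The non-negative function
$K^2Y_K*\rho_j$ is bounded by $C$ everywhere. Outside $B_3(x_j)$ it is at most
\[
CK^2e^{-K(|x-x_j|-2)}+C\delta^2e^{-\frac32k|x-x_j|}\le C\delta^{3/2}\omega_j .
\]
As $k^2\asymp\delta$, the remaining claims follow.
\end{proof}

The point of the next estimate is that it has no additive error term.

\begin{proposition}\label{p:split}
For small $\delta$,
\[
J(\phi)\ge\sum_{i=1}^N\Big(J_\infty(\phi_i)+c\sum_{j\ne i}\omega(x_i-x_j)\Big).
\]
\end{proposition}

\begin{proof}
We have $-\delta^2\Delta\phi_i+a\phi_i+\delta v_i=\rho_i$. Testing this with
$\phi_i$, and \eqref{EL} with $\phi$, gives
\[
\delta J_\infty(\phi_i)=\int_{\R^3}\Big(\frac12\rho_i\phi_i-p(\phi_i)\Big),
\qquad
\delta J(\phi)=\sum_{i=1}^N\int_{V_i}\Big(\frac12\rho\phi-p(\phi)\Big).
\]
Let $\xi_i:=\phi-\phi_i$. Since
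$p(\phi_i)-p(\phi)=-\rho\xi_i+O((|\phi|+|\xi_i|)\xi_i^2)$ on $V_i$,
\begin{equation}\label{taylor}
\delta\Big(J(\phi)-\sum_{i=1}^NJ_\infty(\phi_i)\Big)
\ge\sum_{i=1}^N\Big(-\frac12\int_{V_i}\rho\xi_i
-C\int_{V_i}(|\phi|+|\xi_i|)\xi_i^2-C\int_{V_i^c}|\phi_i|^3\Big).
\end{equation}
By \eqref{phij}, $c\delta\widetilde U\le-\xi_i\le C\delta\widetilde U$ on
$V_i$. On $B_3(x_i)$ we have $\widetilde U\asymp\widetilde U(x_i)\le C$. As
$\rho\ge0$, the first term in the sum is at least $c\delta\widetilde U(x_i)$.
The part of the second integral over $B_3(x_i)$ is at most
$C\delta^2\widetilde U(x_i)$. By \eqref{phij} and periodicity, the remaining
errors add up to at most
\[
C\delta^3\int_{\TT_L}(U\widetilde U^2+\widetilde U^3)
\le C\delta^3\int_{\TT_L}U^{3/2}\widetilde U^{3/2}.
\]

Let $\hat\omega_j:=e^{-\frac54k|x-x_j|}/(1+|x-x_j|)$. H\"older's inequality and
\eqref{sums} with $\beta=\frac12$ give $U^{3/2}\le C\sum_j\hat\omega_j$, and
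$\widetilde U^{3/2}\le C\sum_{j\ne i}\hat\omega_j$ on $V_i$. On $V_i$ we also
have $\hat\omega_j^2\le\hat\omega_j\hat\omega_i$. Hence
$U^{3/2}\widetilde U^{3/2}\le C\sum_{j\ne l}\hat\omega_j\hat\omega_l$
everywhere. From $Y_b*Y_b=e^{-b|x|}/(8\pi b)$ we get
\[
\int_{\R^3}\hat\omega_i\hat\omega_j\le Ck^{-1}e^{-\frac54k|x_i-x_j|}
\le Ck^{-2}\omega(x_i-x_j).
\]
Thus the right side of \eqref{taylor} is at least
$(c\delta-C\delta^2)\sum_{i=1}^N\widetilde U(x_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:kepler}]
Fix a small $\delta$. From here on, constants may depend on it. We have
$m=m_\infty-t\delta$ and $k=k_*+O(t)$, where $k_*:=\kappa_\eps\delta^{1/2}$. By
the definition of $m_\infty$, the functional $Q_*:=Q+m_\infty^2S/\delta$ is
non-negative on $\mathcal A_\infty$. By \eqref{QS},
\begin{equation}\label{lin}
J_\infty(m\psi)=m^2Q_*(\psi)-t\,m^2(m+m_\infty)S(\psi).
\end{equation}

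\emph{Step 1: the critical droplet.} Let $\mathcal F_t$ be the set of all
functions $\phi_i(x_i+\cdot)$ that come from non-zero minimizers with parameter
$t$ and any $\ell\ge1$. For small $t>0$, Lemma~\ref{l:mono} shows that
$\mathcal F_t$ is non-empty, and by Proposition~\ref{p:split} it contains a
function with $J_\infty\le0$. By Lemma~\ref{l:tails}, $\phi_i=\phi+O(\delta)$
in $B_3(x_i)$ and $\int_{B_3(x_i)^c}\phi_i^2=O(\delta^{3/2})$, with constants
independent of $\delta$. So Theorem~\ref{t:drops} gives
\begin{equation}\label{Sq}
S(\varphi/m)=q+o_{\delta\to0}(1)\qquad\text{uniformly for }
\varphi\in\mathcal F_t .
\end{equation}
It follows from \eqref{lin} that
\[
\alpha:=\limsup_{t\to0^+}\ \sup_{\varphi\in\mathcal F_t}
\big(-J_\infty(\varphi)/t\big)
\]
is finite and non-negative. Choose $t_n\to0$ and
$\varphi^n=-\Delta v^n\in\mathcal F_{t_n}$ with
$-J_\infty(\varphi^n)/t_n\to\alpha$.

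The derivatives of $\mathcal K$ of order at most three are
$O((1+|x|^{-2})e^{-k|x|})$. By \eqref{rhoj}, those of $v^n$ are therefore
$O(e^{-k|x|})$, and $v^n$ is bounded in $H^4(\R^3)$. Along a subsequence,
$v^n\to v_*$ in $H^3(\R^3)$, and the derivatives of $v_*$ of order at most
three are $O(e^{-k_*|x|})$. Put
\[
\psi_*:=-\Delta v_*/m_\infty,\qquad A_\eps:=2m_\infty^3S(\psi_*).
\]
By \eqref{lin}, $Q_*(\psi_*)=0$ and $\alpha\le A_\eps$. By \eqref{Sq},
$A_\eps>0$ and $A_\eps\to2q$ as $\eps\to0$.

\emph{Step 2: upper bound.} Fix $\theta\in(0,1)$, and let
$n_t:=\sqrt2\,(k_*L/|\ln t|)^3$ and $r:=(1+\theta)|\ln t|/(2k_*)$. Let
$\zeta_r$ be a cutoff equal to $1$ on $B_{r-1}$ and supported in $B_r$, with
derivatives bounded uniformly in $r$. Set
$\psi_r:=-\Delta(\zeta_rv_*)/m_\infty$. The functional $Q_*$ is a continuous
polynomial on $\mathcal A_\infty$, and it attains its minimum, zero, at
$\psi_*$. Hence
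\[
Q_*(\psi_r)\le C\|\psi_r-\psi_*\|_{\mathcal A_\infty}^2
\le Cr^2e^{-2k_*r}=o(t).
\]
By \eqref{lin}, $J_\infty(m\psi_r)=-(A_\eps+o(1))t$. Since $L/r\to\infty$, a
piece of the face-centered cubic packing provides
$(1-o(1))(1+\theta)^{-3}n_t$ disjoint balls of radius $r$ in $\TT_L$. Place a
copy of $m\psi_r$ in each of them. The potentials have disjoint supports, so
the energies add, and
\begin{equation}\label{kup}
\min J\le-(1-o(1))(1+\theta)^{-3}A_\eps\,t\,n_t .
\end{equation}

\emph{Step 3: lower bound.} By \eqref{kup}, any minimizer $\phi$ is non-zero.
Call a center isolated if its distance from every other point of $X$ is at
least $(1-\theta)|\ln t|/k_*$. Let $N'$ be the number of isolated centers in
$\TT_L$. By Theorem~\ref{t:hales}, $N'\le(1-\theta)^{-3}n_t$. Step 1 gives
$J_\infty(\phi_i)\ge-(A_\eps+o(1))t$ for every $i$. If $x_i$ is not isolated,
then $\sum_{j\ne i}\omega(x_i-x_j)\ge c\,t^{1-\theta}/|\ln t|$. For small $t$,
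Proposition~\ref{p:split} therefore yields
\begin{equation}\label{klow}
\min J\ge-(A_\eps+o(1))\,tN'+t^{1-\theta/2}(N-N').
\end{equation}
Comparing \eqref{kup} with \eqref{klow}, we find $N-N'\le Ct^{\theta/2}n_t$ and
$N'\ge(1-o(1))(1+\theta)^{-3}n_t$. As $\theta$ is arbitrary, we conclude that
$\min J=-(1+o(1))A_\eps tn_t$ and $N=(1+o(1))n_t$, and that all but $o(N)$
centers have the stated separation. The theorem follows from
$k_*L=\kappa_\eps\ell$ and $e_\eps=\eps^{5/3}\ell^{-3}\min J$.
\end{proof}

\end{document}
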